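\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\PGO}{\mathrm{PGO}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\qf}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The rationality problem for groups of type $C_n$}
\author{Claude}
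\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 1$ be an integer. We prove that all absolutely simple groups of type $C_n$, over all fields of characteristic not $2$, are rational varieties if and only if $n$ is odd or $n=2$ (Theorem \ref{main}). For odd $n$, Merkurjev had proved stable rationality, and we remove the auxiliary variables by a cancellation argument. The theorem and this argument have the following consequences.\\
\noindent i) The classical types all of whose adjoint forms are rational are exactly $A_1$, $A_{2m}$, $B_n$ and $C_{2m+1}$.\\
\noindent ii) If $A$ and $B$ are central simple algebras of coprime degrees such that $\SL_1(A)$ and $\SL_1(B)$ are rational, then $\SL_1(A\otimes B)$ is rational. In particular, $\SL_1(C)$ is rational for every algebra $C$ of index $6$.
\end{abstract}

\maketitle

{\bf Keywords.} Rational varieties, classical groups, algebras with involution, $R$-equivalence.

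\section*{Introduction}

Let $F$ be a field of characteristic not $2$. Cayley's transformation shows that special orthogonal and symplectic groups over $F$ are rational varieties. It does not apply to their adjoint quotients. Voskresenskii and Klyachko proved that adjoint groups of type $A_{2m}$ are rational (\cite{VK}). In 1996, Merkurjev computed $R$-equivalence on adjoint classical groups, and found the first ones that are not rational (\cite{Me}). Berhuy, Monsurr\`o and Tignol later gave such examples in types $A_{4m-1}$ and $C_{4m}$ (\cite{BMT}), and Barry and Tignol treated the remaining odd ranks in type $A$ (\cite{BT}). In the positive direction, \cite{Me} contains the following two results.\\

i) Adjoint groups of type $C_n$, with $n$ odd, are stably rational.\\

ii) If the quadratic form $q$ is the product of a Pfister form of dimension at least $2$ and a form of odd dimension, then $\PGO^+(q)$ is stably rational.\\

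Here is how auxiliary variables enter statements of this kind. Let $G$ and $H$ be two groups, each with a character, whose kernels $G_1$ and $H_1$ are connected. Suppose that the two characters take the same values over every extension of $F$. Their fibre product over $\Gm$ is then birational both to $G\times H_1$ and to $G_1\times H$. If $H$, $H_1$ and $G_1$ are rational, $G$ therefore becomes rational after multiplication by $H_1$. Stably rational varieties need not be rational (\cite{BCSS}), so this reasoning does not decide the following assertions.\\

i') Adjoint groups of type $C_n$, with $n$ odd, are rational.\\

ii') For $q$ as in ii), the group $\PGO^+(q)$ is rational.\\

We prove both. We also construct, for every even $n\geq 4$, an adjoint group of type $C_n$ which is not stably rational. To my knowledge, no example was known for $n\equiv 2 \pmod 4$. Together with i'), this gives the main result, Theorem \ref{main}, and completes the list of the classical types whose adjoint forms are all rational (Corollary \ref{list}).

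The positive results rest on one observation. In the cases at hand there is a single variety $Y$ such that, birationally, $G/\Gm=Y\times H/\Gm$ and $G_1=Y\times H_1$. One can then exchange the second factors without knowing anything about $Y$. We obtain $Y$ from a rational section of a torsor, or from a linear slice when no suitable subgroup $H$ is available. Rational sections of torsors are used in a similar way by Florence, to remove auxiliary variables for Severi--Brauer varieties (\cite{Fl}, \S 4). The negative result uses an orthogonal summand scaled by an indeterminate, as in the generic sums of \cite{BT}.

The same observation applies to $\SL_1(A)$, for a central simple algebra $A$. This group is classically rational when $A$ has index at most $3$. Baek and Merkurjev have shown that it is not retract rational when the index is prime to the characteristic and not square-free (\cite{BM}). We reduce the square-free case to that of prime degree, and thereby settle index $6$. Prime degrees $p\geq 5$ are not settled here.

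Section 1 lists the known results that we use. Section 2 introduces full factors (Definition \ref{factor}), proves the cancellation statement (Proposition \ref{cancel}), and gives two ways of constructing full factors. Section 3 contains the proof of the main theorem. The last section treats $\SL_1(A)$ and assertion ii').

\section{Notation, reminders}

We write $F$ for a field. Its characteristic is assumed to be different from $2$ whenever forms or involutions occur, and is arbitrary otherwise. A `variety' is a geometrically integral separated $F$-scheme of finite type, and an `algebraic group' is smooth, connected and affine. We write $X\sim Y$ when $X$ and $Y$ are birational over $F$. Quadratic and hermitian forms are nondegenerate.

For classical groups we follow \cite{KMRT}. Let $A$ be a central simple algebra of degree $2n$, with a symplectic involution $\sigma$. The group $\GSp(A,\sigma)$ consists of the elements $g$ whose multiplier $\mu(g)=\sigma(g)g$ is an invertible scalar. The kernel of $\mu$ is $\Sp(A,\sigma)$, and the quotient by the scalars is $\PGSp(A,\sigma)$. Every absolutely simple group of type $C_n$ has one of these two forms (\cite{KMRT}, \S 26). For a quadratic form $q$ of even dimension, the proper similitudes give in the same way $\GO^+(q)$, $\Or^+(q)$ and $\PGO^+(q)$. We denote by $D(q)$ the set of nonzero values of $q$, and by $G(q)$ the group of multipliers of its similitudes. An involution $\sigma$ is hyperbolic if there is an idempotent $e$ with $\sigma(e)=1-e$. A hermitian form is hyperbolic if and only if its adjoint involution is.

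We shall use the following facts.\\

\noindent (a) The groups $\Sp(A,\sigma)$ and $\Or^+(q)$ are rational, by Cayley's transformation.\\

\noindent (b) A reductive group of absolute rank at most $2$ is rational. Indeed, its variety of maximal tori is rational, and tori of dimension at most $2$ are rational over any field (see \cite{Vo}).\\

\noindent (c) If $\pi$ is a Pfister form, then $G(\pi)=D(\pi)$. A form $\varphi$ of odd dimension is not a zero divisor in the Witt ring (\cite{Lam}, Chapters VIII and X). Applying this to $\qf{1,-\lambda}\otimes\pi\otimes\varphi$, we get
$$G(\pi\otimes\varphi)=D(\pi).$$

\noindent (d) For a central simple algebra $A$, the group $\Nrd(A^\times)$ is generated by the norms from the finite extensions of $F$ which split $A$ (\cite{GS}, \S 2.6).\\

\noindent (e) Let $(A,\sigma)$ be a simple algebra with involution, with centre $Z$, and let $F\subset Z$ be the field fixed by $\sigma$. Let $G$ be the corresponding adjoint $F$-group. Let $G_+(A,\sigma)\subset F^\times$ be the group of multipliers of proper similitudes; in the symplectic and unitary cases, all similitudes are proper. Let $\Hyp(A,\sigma)$ be generated by the norms from the finite extensions of $F$ over which $\sigma$ is hyperbolic, and put $NZ=\{\sigma(z)z,\ z\in Z^\times\}$. Merkurjev's theorem (\cite{Me}, Theorem 1) states that
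$$G(F)/R\simeq G_+(A,\sigma)\,/\,NZ\cdot\Hyp(A,\sigma).$$
This group is trivial if $G$ is stably rational.

\section{Some tools}

\begin{defi}
A normed group is an algebraic group $G$, together with a central subgroup $\Gm\subset G$ and a character $\nu:G\longrightarrow\Gm$ which is nontrivial on this subgroup and has a smooth connected kernel. We put
$$G_1=\ker\nu,\qquad \overline G=G/\Gm.$$
\end{defi}

Our examples are $\GL_1(A)$ with the reduced norm, and $\GSp(A,\sigma)$ and $\GO^+(q)$ with the multiplier. In each of them, one of the two isogenous groups $G_1$ and $\overline G$ is known to be rational. The next definition serves to transfer this property to the other one.

\begin{defi}\label{factor}
Let $G$ be a normed group. Let $P\longrightarrow\overline P$ be a $\Gm$-torsor over a variety, and let $s:P\longrightarrow G$ be a $\Gm$-equivariant morphism. We say that $P$ is a factor of $G$ if there is a locally closed subvariety $Y\subset G$, called a complement, such that
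$$Y\times P\longrightarrow G,\qquad (y,x)\mapsto y\,s(x),$$
is an open immersion.\\
\noindent For an extension $E/F$ and $c\in E^\times$, let $P_c\subset P_E$ be the fibre of $\nu\circ s$ at $c$. We say that the factor is full if $P_1$ is a variety and if, for all $E/F$ and all $c\in\nu(G(E))$, the fibre $P_c$ is an $E$-variety birational to $(P_1)_E$.
\end{defi}

\begin{prop}\label{cancel}
Let $P$ be a full factor of a normed group $G$, with complement $Y$. Then
$$\overline G\sim Y\times\overline P\qquad\text{and}\qquad G_1\sim Y\times P_1.$$
In particular, if $\overline P\sim P_1$, then $\overline G\sim G_1$.
\end{prop}

\begin{proof}
Let $U\subset G$ be the image of $Y\times P$. It is open and stable under $\Gm$, which acts on $P$ alone. Hence $Y\times\overline P=U/\Gm$ is open in $\overline G$.

The open subscheme $U\cap G_1$ of $G_1$ is isomorphic to
$$Z=\{(y,x)\in Y\times P;\ \nu(s(x))=\nu(y)^{-1}\}.$$
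There is an integer $m\neq 0$ such that $\nu(s(t\cdot x))=t^m\nu(s(x))$ for $t\in\Gm$. The projection $Z\longrightarrow Y$ is therefore surjective. In particular $Z$ is nonempty, hence dense in $G_1$, and $F(G_1)$ is the function field of the generic fibre of this projection.

Put $E=F(Y)$, and let $\eta\in G(E)$ be the generic point of $Y$. The generic fibre is $P_c$, with $c=\nu(\eta^{-1})\in\nu(G(E))$. Since $P$ is full, this fibre is birational to $(P_1)_E$. Thus $F(G_1)\simeq F(Y\times P_1)$.
\end{proof}

Our first source of full factors is Hilbert's Theorem 90.

\begin{lem}\label{special}
Let $G$ be a normed group. Let $H\subset G$ be an algebraic subgroup containing $\Gm$, such that $H_1=H\cap G_1$ is smooth and connected. Assume that, for every extension $E/F$,
$$H^1(E,H)=1\qquad\text{and}\qquad\nu(H(E))=\nu(G(E)).$$
Then $H$ is a full factor of $G$. Moreover, the complement $Y$ can be chosen inside $G_1$, and the multiplication $Y\times H_1\longrightarrow G_1$ is then an open immersion.
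\end{lem}

\begin{proof}
Put $E=F(G/H)$. The generic fibre of $G\longrightarrow G/H$ is an $H$-torsor over $E$, so it has a point $\eta\in G(E)$. Multiplying $\eta$ on the right by an element of $H(E)$, we may assume that $\nu(\eta)=1$. Then $\eta$ extends to a section over a dense open subset of $G/H$, with values in $G_1$. Let $Y$ be its image. The section trivializes the torsor, so $Y\times H\longrightarrow G$ is an open immersion. The preimage of $G_1$ is $Y\times H_1$.

Finally, over any extension $E/F$, an element $c\in\nu(G(E))$ equals $\nu(h)$ for some $h\in H(E)$. The fibre $H_c$ is then the translate of $(H_1)_E$ by $h$.
\end{proof}

In our second construction, $P$ is not a group. The torsor is replaced by a system of linear equations.

\begin{lem}\label{slice}
Let $\pi$ be a Pfister form on a space $V$ of dimension at least $2$, and let $\varphi$ be a form on a space $W$ of odd dimension. Then $G=\GO^+(\pi\otimes\varphi)$ has a full factor $P$ such that $\overline P$ and $P_1$ are rational.
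\end{lem}

\begin{proof}
Fix $e\in V$ with $\pi(e)=1$. Put $K=F(\PP(V))$, and let $x_0\in V_K$ span the generic line. By (c), there is a similitude $g_0$ of $\pi_K$ with multiplier $\pi(x_0)^{-1}$. We have $\pi(g_0x_0)=1$, so by Witt's theorem we may assume that $g_0x_0=e$. Composing if necessary with a reflection fixing $e$, we may also assume that $g_0$ is proper.

Choose a dense open subset $\overline P\subset\PP(V)$ over which $x_0$ and $g_0$ are defined, and let $P\subset V-\{0\}$ be its preimage. Let $\Gm$ act on $P$ by $t\cdot x=t^{-1}x$. The formula $s(t^{-1}x_0)=tg_0$ defines an equivariant morphism $s:P\longrightarrow\GO^+(\pi)$, satisfying
$$s(x)x=e,\qquad\mu(s(x))=\pi(x)^{-1}.$$
We regard $s(x)$ as an element of $G$, acting as the identity on $W$.

Identify $V$ with $V\otimes w$ for some nonzero $w\in W$, and choose a linear projection $p:V\otimes W\longrightarrow V$. Let $G'\subset G$ be the open set of those $g$ for which $p\circ g_{|V}$ is invertible. Define
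$$\xi:G'\longrightarrow V,\qquad g\mapsto(p\circ g_{|V})^{-1}(e),$$
and put $Y=\xi^{-1}(e)$ and $U=\xi^{-1}(P)$. Since $s(x)$ preserves $V$ and sends $x$ to $e$, we have $ys(x)\in G'$ and $\xi(ys(x))=x$ for $y\in Y$ and $x\in P$. It follows that $(y,x)\mapsto ys(x)$ is an isomorphism of schemes $Y\times P\longrightarrow U$, with inverse
$$g\mapsto\bigl(g\,s(\xi(g))^{-1},\ \xi(g)\bigr).$$
As $1\in Y$, the open set $U$ is nonempty. Hence $Y$ is a variety, and $P$ is a factor.

Let $c\in\mu(G(E))$. Since $P$ is a cone, $P_c$ is a nonempty open subset of the smooth affine quadric $\pi=c^{-1}$. By (c), this quadric has an $E$-point, so it is $E$-rational. Thus $P$ is full, and $P_1$ is rational.
\end{proof}

\section{The main theorem}

We begin with odd ranks.

\begin{prop}\label{odd}
Let $A$ be a central simple algebra of degree $2n$, with $n$ odd, and let $\sigma$ be a symplectic involution on $A$. Then $\PGSp(A,\sigma)$ is rational.
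\end{prop}

\begin{proof}
The index of $A$ is a power of $2$ dividing $2n$. Hence $\sigma$ is adjoint to a hermitian form $h$ on $Q^n$, where $Q$ is a quaternion algebra, possibly split, with its canonical involution. We may take $h=\qf{a_1,\ldots,a_n}$, with $a_i\in F^\times$. The quadratic form $x\mapsto h(x,x)$ is then $n_Q\otimes\varphi$, where $n_Q$ is the norm form of $Q$ and $\varphi=\qf{a_1,\ldots,a_n}$.

Put $G=\GSp(A,\sigma)$. Let $H=\GL_1(Q)$ act on the right module $Q^n$ by left multiplication on all coordinates. This embeds $H$ in $G$, and $\mu$ restricts to the reduced norm of $Q$. Let $E/F$ be an extension. We have $H^1(E,H)=1$ by Hilbert's Theorem 90. A similitude of $h_E$ is a similitude of $(n_Q\otimes\varphi)_E$ with the same multiplier. As $n$ is odd, (c) gives
$$\mu(G(E))\subset D((n_Q)_E)=\mu(H(E)).$$
By Lemma \ref{special}, $H$ is a full factor of $G$. The groups $\overline H=\PGL_1(Q)$ and $H_1=\SL_1(Q)$ are both rational of dimension $3$. Proposition \ref{cancel} yields $\PGSp(A,\sigma)\sim\Sp(A,\sigma)$, and we conclude by (a).
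\end{proof}

We now turn to even ranks.

\begin{defi}\label{example}
Let $k$ be an algebraically closed field of characteristic not $2$, and put
$$F=k((a))((b))((c))((d))((t)),\qquad D=(a,b)_F\otimes(c,d)_F.$$
Let $\alpha,\beta,\gamma,\delta$ be the standard generators of $D$, with squares $a,b,c,d$. Let $\theta$ be the involution of $D$ such that
$$\theta(\alpha)=-\alpha,\quad\theta(\beta)=-\beta,\quad\theta(\gamma)=\gamma,\quad\theta(\delta)=\delta.$$
For $r\geq 2$, let $h_r$ be the hermitian form of rank $r$ over $(D,\theta)$ obtained by adding hyperbolic planes $\qf{1,-1}$ to
$$\qf{1,\gamma}\ \text{ if $r$ is even},\qquad\qf{1,\gamma,t}\ \text{ if $r$ is odd}.$$
We denote by $\sigma_r$ the adjoint involution on $M_r(D)$.
\end{defi}

The involution $\theta$ is symplectic on the first factor of $D$ and orthogonal on the second. Hence $\theta$ and $\sigma_r$ are symplectic. By `monomials' we mean the sixteen elements $\alpha^i\beta^j\gamma^l\delta^m$ with exponents in $\{0,1\}$.

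The field $F$ is henselian for its natural valuation $v$, with value group $\mathbb Z^5$ and residue field $k$. Let $L/F$ be a finite extension, and let $\Gamma_L$ be its value group. An element of $L^\times$ is a square if and only if its value lies in $2\Gamma_L$. In particular, a diagonal quadratic form over $L$ whose coefficients lie in distinct square classes is anisotropic, since its nonzero terms have distinct values.

\begin{lem}\label{nonhyp}
Let $L/F$ be a finite extension such that $a,b,c,t$ are independent in $L^\times/L^{\times 2}$. Then $h_r$ is not hyperbolic over $L$.
\end{lem}

\begin{proof}
By Witt cancellation, we may assume that $r=2$ or $r=3$. There are two cases.

\smallskip
\noindent i) Suppose that $a,b,c,d$ are independent in $L^\times/L^{\times 2}$. For a monomial $m$, put $w(m)=\frac12v(m^2)$. These sixteen elements of $\frac12\Gamma_L$ are distinct modulo $\Gamma_L$. For a nonzero element $x=\sum x_mm$ of $D_L$, the minimum
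$$w(x)=\min_m\,\bigl(v(x_m)+w(m)\bigr)$$
is therefore attained by a single term. Multiplying these leading terms, we see that $xy\neq0$ and $w(xy)=w(x)+w(y)$ for nonzero $x$ and $y$. So $D_L$ is a division algebra, and $h_3$, which has odd rank, is not hyperbolic. Moreover $\theta$ preserves $w$, so that
$$w(\theta(x)x)=2w(x)\in\Gamma_L,\qquad w(\theta(y)\gamma y)=2w(y)+\tfrac12v(c)\notin\Gamma_L.$$
Hence $h_2$ is anisotropic over $L$.

\smallskip
\noindent ii) Suppose that $d$ lies in the subgroup generated by $a,b,c$ and $L^{\times2}$. There is then an $L$-multiple $\epsilon$ of a monomial containing $\delta$, such that $\epsilon^2=1$. It anticommutes with $\gamma$.

The involution $\theta_1=\theta$ is adjoint to $\qf1$ and to $\qf t$. The involution $\theta_2:x\mapsto\gamma^{-1}\theta(x)\gamma$ is adjoint to $\qf\gamma$. Both are symplectic, fix $\gamma$, and multiply each monomial by a sign. Their signs on $\epsilon$ are opposite. The one which sends $\epsilon$ to $-\epsilon$ is hyperbolic, as the idempotent $(1+\epsilon)/2$ shows. Let $\theta'$ be the other one.

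Choose $\alpha'\in\{\alpha,\alpha\gamma\}$ and $\beta'\in\{\beta,\beta\gamma\}$ commuting with $\epsilon$. They commute with $\gamma$ and anticommute with each other, so they generate a quaternion algebra $Q$. The elements $\epsilon$ and $\gamma$ generate a copy of $M_2(L)$, with
$$\epsilon=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\gamma=\begin{pmatrix}0&c\\1&0\end{pmatrix}.$$
We get $D_L=Q\otimes M_2(L)$, and both factors are stable under $\theta'$. Since $\theta'$ fixes $\epsilon$ and $\gamma$, its restriction to $M_2(L)$ is adjoint to the quadratic form $\qf{1,c}$. Its restriction to $Q$ is then symplectic, hence canonical. Thus $\theta'$ is adjoint to the hermitian form $\qf{1,c}$ over $Q$.

Now consider the hermitian form $\qf{1,c}\otimes\qf{1,t}$ over $Q$. Its associated quadratic form is $n_Q\otimes\qf{1,c}\otimes\qf{1,t}$. Up to squares, the coefficients of this form are the sixteen products of $a,b,c,t$, so it is anisotropic. Consequently, if $h'$ is a form of rank one over $(D_L,\theta)$ with adjoint involution $\theta'$, then neither $h'$ nor $h'\perp th'$ is hyperbolic.

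If $\theta'=\theta_2$, the forms $\qf1$ and $\qf t$ are hyperbolic over $L$, and $h_r$ is Witt equivalent to $h'=\qf\gamma$. If $\theta'=\theta_1$, the form $\qf\gamma$ is hyperbolic over $L$, and $h_r$ is Witt equivalent to $h'=\qf1$ or to $h'\perp th'$. In both cases $h_r$ is not hyperbolic.
\end{proof}

\begin{prop}\label{even}
For every $r\geq2$, the group $G=\PGSp(M_r(D),\sigma_r)$, of type $C_{2r}$, satisfies $G(F)/R\neq1$. In particular, it is not stably rational.
\end{prop}

\begin{proof}
Let $S\subset F^\times$ be the subgroup generated by $a,b,c,t$ and the squares. It does not contain $d$.

Let $L/F$ be a finite extension over which $\sigma_r$ is hyperbolic. By Lemma \ref{nonhyp}, $L$ contains $F(\sqrt u)$ for some nonsquare $u\in S$. A norm from $L$ is thus of the form $x^2-uy^2$, with $x,y\in F$. The two terms have different values, so this norm lies in the square class of $1$ or of $u$. We have shown that
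$$F^{\times2}\cdot\Hyp(M_r(D),\sigma_r)\subset S.$$

On the other hand, each diagonal coefficient $z$ of $h_r$ satisfies $\theta(\delta)z\delta=\pm dz$. A suitable diagonal matrix with entries $\delta$ and $\sqrt{-1}\,\delta$ is therefore a similitude of $h_r$ with multiplier $d$. Since $d\notin S$, the result follows from (e).
\end{proof}

\begin{thm}\label{main}
Let $n\geq1$ be an integer.\\
\noindent i) If $n$ is odd or $n=2$, every absolutely simple group of type $C_n$, over any field of characteristic not $2$, is rational.\\
\noindent ii) For every other $n$, and in every characteristic other than $2$, there is an adjoint group of type $C_n$ which is not stably rational.
\end{thm}

\begin{proof}
Simply connected groups are rational by (a). For adjoint groups, apply Proposition \ref{odd} if $n$ is odd, and (b) if $n=2$. Assertion ii) is Proposition \ref{even}, with $n=2r$.
\end{proof}

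\begin{coro}\label{list}
Let $X$ be one of the types $A_n$ $(n\geq1)$, $B_n$ $(n\geq2)$, $C_n$ $(n\geq3)$, $D_n$ $(n\geq4)$. The following conditions on absolutely simple adjoint groups, over fields of characteristic not $2$, are equivalent.\\
\noindent i) All those of type $X$ are rational.\\
\noindent ii) All those of type $X$ are stably rational.\\
\noindent iii) $X$ is $A_1$, $A_{2m}$, $B_n$ or $C_{2m+1}$.
\end{coro}

\begin{proof}
Type $C$ is Theorem \ref{main}, and the other types are known. Adjoint groups of inner type $A$, which include all those of type $A_1$, are open in projective spaces. Those of outer type $A_{2m}$ are rational by \cite{VK}, and those of type $B_n$ by (a). In \cite{Me}, Merkurjev obtains a quadratic form $q$ of dimension $6$, over a suitable field $F$, with $\PGO^+(q)(F)/R\neq1$. Adding hyperbolic planes does not change the quotient in (e), so this excludes every type $D_n$.

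The types $A_{2r-1}$, for $r\geq2$, are excluded by \cite{Me}, \cite{BMT} and \cite{BT}. One can also read this off Definition \ref{example}. Let $D'\subset D$ be generated by $\alpha,\gamma,\delta$. It is a quaternion algebra over $Z=F(\sqrt a)$, and $\sigma_r$ restricts to a unitary involution on $M_r(D')$. If this restriction is hyperbolic over $L$, so is $\sigma_r$. Moreover $NZ\subset S$, and the similitude of multiplier $d$ constructed above belongs to $M_r(D')$. We conclude again by (e).
\end{proof}

\begin{rem}
The corollary is a statement about types. It does not say that an individual stably rational adjoint group, of type $D_n$ for instance, is rational.
\end{rem}

\section{Some applications of Proposition \ref{cancel}}

In Proposition \ref{odd}, rationality passed from $G_1$ to $\overline G$. For $\SL_1(A)$, it passes in the opposite direction. Our use of coprime degrees is analogous to the one made in \cite{Sch} for generic algebras, and in \cite{Fl} for Severi--Brauer varieties.

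\begin{prop}\label{tensor}
Let $A$ and $B$ be central simple algebras of coprime degrees $m$ and $n$, over any field. There is a variety $Y$ such that $Y\times\A^{m^2+n^2-2}$ is rational and
$$\SL_1(A\otimes B)\sim Y\times\SL_1(A)\times\SL_1(B).$$
This equivalence is equivariant for right multiplication by $\SL_1(A)\times\SL_1(B)$. In particular, if $\SL_1(A)$ and $\SL_1(B)$ are rational, so is $\SL_1(A\otimes B)$.
\end{prop}

\begin{proof}
Put $G=\GL_1(A\otimes B)$, with $\nu=\Nrd$. Let $H$ be the image of $\GL_1(A)\times\GL_1(B)$ under $(x,y)\mapsto x\otimes y$. We have a central extension
$$1\longrightarrow\Gm\longrightarrow\GL_1(A)\times\GL_1(B)\longrightarrow H\longrightarrow1,$$
where $\Gm$ is embedded by $t\mapsto(t,t^{-1})$. Clearly $\overline H=\PGL_1(A)\times\PGL_1(B)$, and
$$\nu(x\otimes y)=\Nrd(x)^n\,\Nrd(y)^m.$$
As $m$ and $n$ are coprime, $t\mapsto(t^m,t^{-n})$ is an isomorphism of $\Gm$ onto the subgroup scheme $\{u^nv^m=1\}$ of $\Gm^2$. The preimage of $H_1$ in $\GL_1(A)\times\GL_1(B)$ is thus the direct product of the above $\Gm$ and of $\SL_1(A)\times\SL_1(B)$. Hence $H_1=\SL_1(A)\times\SL_1(B)$.

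Let us check the two hypotheses of Lemma \ref{special} over an extension $E/F$. The connecting map $H^1(E,H)\longrightarrow\mathrm{Br}(E)$ factors through $H^1(E,\PGL_1(A))$, so its image is killed by $m$. It is likewise killed by $n$, hence trivial. Every class therefore lifts to $\GL_1(A)\times\GL_1(B)$, and Hilbert's Theorem 90 gives $H^1(E,H)=1$.

The Brauer classes of $A$ and $B$ are multiples of that of $A\otimes B$. A splitting field of $A\otimes B$ thus splits both algebras. By (d), any $c\in\nu(G(E))$ can be written $c=\Nrd(x)=\Nrd(y)$, with $x\in A_E^\times$ and $y\in B_E^\times$. Choosing integers $i,j$ with $in+jm=1$, we get $c=\nu(x^i\otimes y^j)\in\nu(H(E))$.

Lemma \ref{special} now provides $Y$ and the equivariant equivalence $G_1\sim Y\times H_1$. By Proposition \ref{cancel}, $Y\times\overline H$ is birational to the rational variety $\PGL_1(A\otimes B)$. It remains to note that $\overline H$ is rational, and that $\overline H$ and $H_1$ both have dimension $m^2+n^2-2$.
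\end{proof}

\begin{prop}\label{six}
Let $C$ be a central simple algebra, and let $D=\bigotimes_pD_p$ be the primary decomposition of its underlying division algebra. If all the groups $\SL_1(D_p)$ are rational, then $\SL_1(C)$ is rational. This is the case when the index of $C$ divides $6$.
\end{prop}

\begin{proof}
By Proposition \ref{tensor} and induction, $\SL_1(D)$ is rational. Write $C=M_r(D)$. By Gauss decomposition, $\SL_1(C)$ is birational to the product of an affine space and
$$\{(x_1,\ldots,x_r)\in\GL_1(D)^r;\ \Nrd(x_1\cdots x_r)=1\}.$$
Replacing $x_1$ by the product $x_1\cdots x_r$ identifies the latter variety with $\SL_1(D)\times\GL_1(D)^{r-1}$, which is rational. The last assertion follows from (b).
\end{proof}

\begin{rem}
Suppose that the index of $C$ is prime to the characteristic of $F$. By \cite{BM}, $\SL_1(C)$ can be rational only if this index is square-free. For an index of the form $2^i3^j$, we conclude that $\SL_1(C)$ is rational if and only if $i\leq1$ and $j\leq 1$. Proposition \ref{six} reduces the converse in general to division algebras of prime degree $p\geq5$, about which our method says nothing.
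\end{rem}

\begin{prop}
Every absolutely simple group of inner type $A_5$ is rational.
\end{prop}

\begin{proof}
Such a group is $\SL_1(A\otimes B)/(\mu_i\times\mu_j)$, where $A$ and $B$ have degrees $2$ and $3$, and where $i$ divides $2$ and $j$ divides $3$. By the equivariance in Proposition \ref{tensor}, it is birational to
$$Y\times(\SL_1(A)/\mu_i)\times(\SL_1(B)/\mu_j).$$
By (b), the last two factors are rational, of dimensions $3$ and $8$. Since $Y\times\A^{11}$ is rational, the result follows.
\end{proof}

\begin{prop}
Let $\pi$ be a Pfister form of dimension at least $2$, and let $\varphi$ be a quadratic form of odd dimension. Then $\PGO^+(\pi\otimes\varphi)$ is rational.
\end{prop}

\begin{proof}
Let $P$ be the full factor of Lemma \ref{slice}. The varieties $\overline P$ and $P_1$ are rational of the same dimension. Proposition \ref{cancel} gives $\PGO^+(\pi\otimes\varphi)\sim\Or^+(\pi\otimes\varphi)$, and the latter group is rational by (a).
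\end{proof}

\end{document}
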